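\documentclass[reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{ltheorem}{Theorem}
\renewcommand{\theltheorem}{\Alph{ltheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\emp}{\mathsf e}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Imag}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sone}{\mathbb S^1}
\newcommand{\eps}{\varepsilon}
\newcommand{\cK}{\mathcal K}
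\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cB}{\mathcal B}
\newcommand{\ii}{\mathrm i}

\title{Emergence of partially hyperbolic surface maps with critical points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Lebesgue typical orbits of partially hyperbolic endomorphisms of the annulus and of the torus. Critical points are allowed, and we assume neither genericity, nor a skew-product structure, nor a sign for the center exponent. Under a non-flatness condition, we prove that finitely many physical measures describe almost every orbit, unless exponentially many inverse branches produce unstable curves that agree to infinite order. This obstruction can be ruled out by hand in explicit families. In particular, for $d\geq4$, the forced quadratic map $(x,t)\mapsto(dx,\,a+\alpha\sin2\pi x-t^2)$ on a trapping annulus satisfies the conclusion of the Palis conjecture, and has bounded emergence, for \emph{every} $a$ and \emph{every} $\alpha\neq0$. For $\alpha=0$ this is false.
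\end{abstract}

\maketitle

%======================================================================
\section{Introduction}
%======================================================================

A chaotic map amplifies small errors so quickly that no single orbit can be followed for long. What one can often describe is the proportion of time that an orbit spends in each region. For a map $F\colon M\to M$, this information is carried by the \emph{empirical measures}
\[
\emp_n(z):=\frac1n\sum_{j=0}^{n-1}\delta_{F^j(z)}.
\]
The \emph{basin} of a probability $m$ is the set of points $z$ with $\emp_n(z)\to m$ in the weak-$*$ topology, and $m$ is \emph{physical} when its basin has positive volume. We say that $F$ has the \emph{Palis property} if it has finitely many physical measures and almost every point lies in one of their basins. Palis \cite{Pa00} conjectured that typical systems have this property.

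For partially hyperbolic diffeomorphisms, the property is known under various assumptions on the sign of the center exponents; see \cite{BV00,ABV00,CM26}. Viana and Yang \cite{VY13} proved it for generic skew-products with circle fibers. Tsujii \cite{Ts05} proved it for generic partially hyperbolic endomorphisms of surfaces, where the center exponent may vanish, and Tsujii and Zhang \cite{TZ26} have recently studied neighborhoods of time-one maps of generic Anosov flows.

A generic theorem does not tell us what a given map does. Costa and Poletti \cite{CP26} therefore considered \emph{all} partially hyperbolic skew-products by circle diffeomorphisms over an Axiom A base. They measured statistical complexity by Berger's \emph{emergence} \cite{Be17,BB21}, the number of measures needed to describe typical orbits with precision $\eps$, and showed that it is $O(\eps^{-1})$. Their proof uses the cyclic order of the fibers. The one-dimensional result of Costa and Santiago that they discuss likewise assumes that there are no critical points.

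Critical points change the picture. Almost every quadratic map $t\mapsto a-t^2$ has the Palis property \cite{Ly02}, but Hofbauer and Keller \cite{HK90} found parameters for which the empirical measures of almost every point diverge. Viana \cite{Vi97} coupled the quadratic family to an expanding map:
\begin{equation}\label{eq:viana}
F(x,t)=\bigl(dx \bmod 1,\ a+\alpha\sin2\pi x-t^2\bigr).
\end{equation}
These maps are well understood when $a$ is a Misiurewicz parameter and $\alpha$ is small \cite{Vi97,Al00,BST03,HS13}.

\emph{Does the wild behavior of the exceptional quadratic maps survive the coupling, for some choice of the parameters?} Our first result says that it never does.

\begin{ltheorem}\label{thm:A}
Let $d\geq4$ be an integer, $a\in\R$ and $\alpha\neq0$. Let $I$ be a compact interval such that the map \eqref{eq:viana} sends $\Sone\times I$ into its interior. Then this map, and every map $C^\infty$-close to it, has the Palis property on $\Sone\times I$. In particular its emergence is bounded.
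\end{ltheorem}

Such an interval exists, for instance, for each $a\in(-\frac14,2)$ and all small $\alpha$. No parameter is excluded, and the nearby maps need not be skew-products.

Theorem~\ref{thm:A} comes from a dichotomy for general partially hyperbolic surface maps, stated in the next section. The closest earlier work is \cite{Ts05}, from which we take the idea that transverse unstable curves force absolute continuity. Tsujii works with a quantitative transversality condition on tangent directions, and verifies it for generic maps. When $d$ is large, transversality of this first-order kind is visible for \eqref{eq:viana} in the estimates of \cite{Vi97}, although we know of no statement covering all parameters even in that case.

The new point here is that no estimate on angles is needed. It is enough that the unstable curves coming from different pasts be \emph{different}, however high their order of contact. For analytic maps this can be read from the behavior of the curves in the complex plane. A dichotomy between transversality and contact of arbitrarily high order also appears in the work of Eskin, Potrie and Zhang \cite{EPZ23} on three-dimensional diffeomorphisms, with different methods. We also use Dolgopyat's standard pairs \cite{Do04} and Ruelle's folding entropy \cite{Ru96}.

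\subsection*{AI Declaration}
This paper was written by an AI system.

%======================================================================
\section{Definitions and Statements}\label{sec:def}
%======================================================================

Let $M=\Sone\times I$, where $\Sone=\R/\Z$ and $I$ is a compact interval or the circle. Let $\Leb$ be the normalized area and $W_1$ the Wasserstein distance. The emergence $\mathcal E_{\Leb}(F)(\eps)$ is the least $N$ for which there are probabilities $m_1,\dots,m_N$ with
\[
\limsup_{n\to\infty}\int\min_{i\le N}W_1(\emp_n(z),m_i)\,d\Leb(z)\le\eps .
\]
By dominated convergence, the emergence of a map with the Palis property is at most the number of its physical measures, for every $\eps$.

Let $F=(f,g)\colon M\to\operatorname{int}M$ be a $C^\infty$ map, and write $z=(x,t)$. The derivative sends the vector $(1,s)$ to $J\cdot(1,S)$, where
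\[
J(z,s)=\partial_xf+s\,\partial_tf,\qquad S(z,s)=\frac{\partial_xg+s\,\partial_tg}{J(z,s)} .
\]
We call $F$ \emph{partially hyperbolic} if there is $C_1>0$ such that
\[
J>1,\qquad |S|<C_1,\qquad |\det DF|<J^2\qquad\text{whenever }|s|\le C_1 .
\]
Fix $\sigma>1$ and $\theta\in(0,1)$ with $J\geq\sigma$ and $|\det DF|\le\theta J^2$ on this range of slopes. A skew-product $(x,t)\mapsto(dx,g(x,t))$ with $d\geq2$ is partially hyperbolic exactly when $|\partial_tg|<d$. The \emph{center exponent} $\lambda^c$ is the Birkhoff average of $\log J^c$, where $J^c=|\det DF|/J$. It is the smaller Lyapunov exponent.

A \emph{jet} is a sequence $\xi=(z,s_1,s_2,\dots)$, seen as the Taylor series of a graph $t=\gamma(x)$ through $z$, with $s_r=\gamma^{(r)}(x)$. Its \emph{$1$-jet} is $(z,s_1)$. The map $F$ acts on $1$-jets by $F_1(z,s)=(F(z),S(z,s))$. It acts on jets by a map $F_\infty$ whose higher coordinates have the form
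\begin{equation}\label{eq:jets}
s_r\longmapsto\frac{\det DF(z)}{J(z,s_1)^{r+1}}\,s_r+Q_r(z,s_1,\dots,s_{r-1}),\qquad r\geq2,
\end{equation}
with $Q_r$ smooth. Since $\partial_sS=\det DF/J^2$, the $r$-th coordinate of $F_\infty$ is a $\theta$-contraction of $s_r$, for every $r\geq1$. We can thus choose $C_2,C_3,\dots>0$ so that the compact set $\cK=\{|s_r|\le C_r\text{ for all }r\}$ is forward invariant. The set of \emph{unstable jets} is
\[
\cL:=\bigcap_{n\geq0}F_\infty^n(\cK),\qquad F_\infty(\cL)=\cL .
\]
By the same contraction and induction on $r$, the elements of $\cL$ are the limits $\lim_nF_\infty^n(z_n,0,0,\dots)$, where $(z_n)$ is a backward orbit in $M$. In particular $\cL$ does not depend on the constants $C_r$. We write $J_n$ for the product of $J$ along $n$ consecutive iterates of a jet.

\begin{definition}
The map $F$ is \emph{non-flat} if the Taylor series of $\det DF$ is nonzero along every unstable jet, and along every level curve of $f$ at each of its points. It is \emph{separating} if there is $N\geq1$ such that
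\[
\sum_{\xi'\in\cL,\ F^N_\infty(\xi')=\xi}\frac1{J_N(\xi')}<1\qquad\text{for every }\xi\in\cL .
\]
\end{definition}

A skew-product over $x\mapsto dx$ is separating when, for some $N$, each unstable jet has fewer than $d^N$ preimages under $F^N_\infty$ in $\cL$.

A smooth function $\gamma\colon\R\to I$ is an \emph{admissible curve} if all its jets lie in $\cK$. An $F_\infty$-invariant probability is \emph{$u$-Gibbs} if it is bounded by a constant multiple of an average of Lebesgue measures on the jets of admissible curves, taken over intervals of length between $1$ and $2$. The \emph{folding entropy} of a map $T$ with respect to a probability $\mu$ is the conditional entropy
\[
H_\mu(T):=H\bigl(Y\mid T(Y)\bigr),\qquad Y\text{ distributed according to }\mu .
\]
We call a $u$-Gibbs measure $\mu$ \emph{coalescent} if $\lambda^c\geq0$ almost everywhere and
\[
H_\mu(F_\infty)\geq\int\log|\det DF|\,d\mu .
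\]
So a typical unstable jet of a coalescent measure is shared by exponentially many pasts. The basic example is an invariant graph of a skew-product with zero center exponent.

\begin{ltheorem}\label{thm:B}
Let $F$ be partially hyperbolic and non-flat. Then at least one of the following holds:
\begin{itemize}
\item $F$ has the Palis property, and each physical measure is ergodic and either is absolutely continuous or has negative center exponent;
\item $F$ has a coalescent measure.
\end{itemize}
\end{ltheorem}

\begin{ltheorem}\label{thm:C}
The partially hyperbolic maps that are non-flat and separating form an open set in the $C^\infty$ topology. They have no coalescent measure. Hence they have the Palis property and bounded emergence.
\end{ltheorem}

\begin{ltheorem}\label{thm:D}
Let $I$ be an interval and $d\geq2$. Consider the partially hyperbolic skew-products $F(x,t)=(dx,g(x,t))$ of $M$.
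\begin{enumerate}[label=(\roman*)]
\item Suppose that $g(x,t)=P(t)+\phi(x)$, where $P$ is a polynomial of degree $k\geq1$, $\phi$ is a trigonometric polynomial of degree $m\geq1$, and $k\gcd(m,d)<d$. Then $F$ is non-flat and separating.
\item The non-flat separating maps are $C^\infty$-dense among these skew-products. Every real-analytic one is a limit of such maps, uniformly on a complex neighborhood of $M$.
\end{enumerate}
\end{ltheorem}

\begin{remark}
These results do not determine the sign of the center exponent. They give no bound on the emergence of a map that has a coalescent measure, and we prove density only among skew-products. They do not address the question, raised in \cite{CP26}, of general diffeomorphisms with one-dimensional center.
\end{remark}

Throughout, $K$ denotes a constant that may change from line to line, and $|E|$ is the Lebesgue measure of $E\subset\R$. If $I$ is the circle, local computations are made in the universal cover.

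%======================================================================
\section{Standard measures and folding entropy}\label{sec:standard}
%======================================================================

In this section and the next, $F$ is partially hyperbolic and non-flat. We show that a singular limit of iterates of area has large folding entropy, even when the tangent direction is recorded.

\begin{lemma}\label{lem:nonflat}
There are $n_0,q\geq1$ and $K,\beta>0$ such that, for every $s>0$:
\begin{enumerate}[label=(\roman*)]
\item each point has at most $q$ preimages, and $\Leb\{|\det DF|\le s\}\le Ks^\beta$;
\item if all the jets of $\gamma$ lie in $F^{n_0}_\infty(\cK)$ and $U$ is an interval with $|U|\le2$, then
\[
|\{x\in U:|\det DF(x,\gamma(x))|\le s\}|\le Ks^\beta .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Each derivative of $\det DF$ along a jet is a continuous function of the jet. By compactness there are $r$, $c>0$ and $n_0$ such that, along any jet of $F_\infty^{n_0}(\cK)$, some derivative of order at most $r$ has modulus at least $c$. The derivatives of order at most $r+1$ are uniformly bounded. So $U$ splits into boundedly many intervals, on each of which one fixed derivative of order $j\le r$ has modulus at least $c/2$. If $|h^{(j)}|\geq c/2$ on an interval and $j\geq1$, then $h$ has at most $j$ zeros there and $|\{|h|\le s\}|\le Ks^{1/j}$. This gives (ii).

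The same argument applies to the level curves of $f$, and Fubini's theorem gives the estimate in (i). Along such a curve, parametrized by $t$, the derivative of $g$ is $\det DF/\partial_xf$, which has boundedly many zeros. This bounds the number of preimages.
\end{proof}

\subsection*{Standard measures}

Let $\cX$ be the space of pairs $(x,\gamma)$, with $x\in\R$ and $\gamma$ admissible, modulo simultaneous integer translations. It is compact for the topology of $C^\infty$ convergence on compact sets. The image of the graph of $\gamma$ is again the graph of an admissible curve, so $F$ induces a continuous map $\Phi\colon\cX\to\cX$. A measure $\mu$ on $\cX$ projects to jets, to $1$-jets and to $M$. We write $\mu^1$ for its projection to $1$-jets.

A \emph{standard pair} $\ell=(\gamma,U,\rho)$ consists of a curve with all its jets in $F_\infty^{n_0}(\cK)$, an interval $U$ with $1\le|U|\le2$, and a probability density $\rho$ on $U$ such that $\log\rho$ is $\Lambda$-Lipschitz. We identify $\ell$ with the probability $\int_U\delta_{(x,\gamma)}\rho(x)\,dx$ on $\cX$. Modulo translations, the standard pairs form a compact space, and their densities are uniformly bounded above and below. A \emph{standard measure} is an average $\int\ell\,d\Pi(\ell)$.

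Pushing forward a pair divides its density by $J$ and expands distances by at least $\sigma$. So, if $\Lambda$ is fixed large enough, the image can be cut into standard pairs. Thus the standard measures form a compact convex set, preserved by $\Phi_*$. By Lemma~\ref{lem:nonflat}(ii), $\log|\det DF|$ is uniformly integrable on this set, and its integral is a continuous function of the measure.

Let $R\subset M$ be a rectangle. Lift the normalized area on $R$ to a measure $\omega_R$ on $\cX$, using horizontal curves. Choose $p=p(R)$ so large that $\Phi^p_*\omega_R$ is standard, and set
\[
\nu_{R,n}:=\frac1n\sum_{j=p}^{p+n-1}\Phi_*^j\omega_R .
\]

\begin{lemma}\label{lem:production}
The projection $m$ of $\nu_{R,n}$ to $M$ is absolutely continuous, and
\[
H_m(F)\geq\int\log|\det DF|\,dm-\frac{K_R}n ,
\]
where $K_R$ does not depend on $n$.
\end{lemma}

\begin{proof}
The critical set has zero area, so $F$ pushes a density $\rho$ to the density
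\[
\mathsf P\rho(z)=\sum_{F(y)=z}\frac{\rho(y)}{|\det DF(y)|}.
\]
For $e>1$ we have $\int(\mathsf P\rho)^e\le q^{e-1}\int\rho^e|\det DF|^{1-e}$. By H\"older's inequality and Lemma~\ref{lem:nonflat}(i), $\mathsf P$ preserves $\bigcup_{e>1}L^e$. Hence the projection $m_j$ of $\Phi^j_*\omega_R$ has a density $\rho_j$ with $0\le\Delta_j:=\int\rho_j\log\rho_j\,d\Leb<\infty$.

Under $m_j$, the conditional probability of $y$ given $F(y)$ is $\rho_j(y)/\bigl(|\det DF(y)|\,\rho_{j+1}(F(y))\bigr)$. Therefore
\[
H_{m_j}(F)=\int\log|\det DF|\,dm_j+\Delta_{j+1}-\Delta_j .
\]
Average over $j$ and use the concavity of conditional entropy. The lemma follows with $K_R=\Delta_p$.
\end{proof}

\subsection*{Singular limits}

The next lemma is the transversality mechanism of \cite{Ts05} in its simplest form.

\begin{lemma}\label{lem:transverse}
Let $\nu$ be a standard measure whose projection to $M$ has a density $\rho$. Let $(Z,\Theta)$ have law $\nu^1$, and let $\Theta'$ be a copy of $\Theta$ that is conditionally independent of $\Theta$ given $Z$. For each $\eta>0$ there is $K_\eta$, independent of $\nu$, such that
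\[
\PP\bigl(|\Theta-\Theta'|>3\eta,\ \rho(Z)>L\bigr)\le K_\eta/L\qquad\text{for all }L>0 .
\]
\end{lemma}

\begin{proof}
Let $V,W$ be intervals of slopes at distance at least $\eta$. Let $\rho_V,\rho_W$ be the densities of the parts of the law of $Z$ where $\Theta\in V$ and $\Theta\in W$. Let $\rho_V^\delta,\rho_W^\delta$ be their convolutions, in the variable $t$, with $\delta^{-1}1_{[0,\delta]}$. Expanding $\nu$ in standard pairs, we see that $\int\rho_V^\delta\rho_W^\delta$ is at most $K/\delta$ times the supremum, over admissible $\gamma,\tilde\gamma$, of
\[
\bigl|\{x\in[0,1]:|\gamma(x)-\tilde\gamma(x)|\le\delta,\ |\gamma'(x)-\tilde\gamma'(x)|\geq\eta\}\bigr| .
\]
Cut $[0,1]$ into intervals of length at most $\min\{1,\eta/(4C_2)\}$. On an interval that meets this set we have $|\gamma'-\tilde\gamma'|\geq\eta/2$, so the set occupies a measure at most $K\delta/\eta$ in it. Letting $\delta\to0$, Fatou's lemma gives $\int\rho_V\rho_W\le K_\eta$. Hence
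\[
\PP(\Theta\in V,\ \Theta'\in W,\ \rho(Z)>L)=\int_{\{\rho>L\}}\frac{\rho_V\rho_W}{\rho}\,d\Leb\le \frac{K_\eta}L .
\]
Finitely many such products $V\times W$ cover the pairs of slopes at distance greater than $3\eta$.
\end{proof}

\begin{proposition}\label{prop:singular}
Let $\nu_k\to\mu$ be standard measures whose projections $m_k$ to $M$ are absolutely continuous. Assume that:
\begin{enumerate}[label=(\alph*)]
\item $\Phi_*\nu_k-\nu_k\to0$ in total variation;
\item there are sets $B_k\subset M$ with $\Leb(B_k)\to0$ and $m_k(B_k)\to1$;
\item $H_{m_k}(F)\geq\int\log|\det DF|\,dm_k-o(1)$.
\end{enumerate}
Then $\mu$ is an invariant standard measure and $H_{\mu^1}(F_1)\geq\int\log|\det DF|\,d\mu$.
\end{proposition}

\begin{proof}
Invariance follows from (a). Let $Y$ be the base point of a random $1$-jet and let $(Z,\Theta)$ be the image of this $1$-jet under $F_1$. We write $H_k$ and $H_\infty$ for entropies computed when the $1$-jet has law $\nu_k^1$ and $\mu^1$, respectively. All the partitions below are finite, and their boundaries are null for the limit law.

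Let $\mathcal R$ be a partition of the slopes into intervals. We claim that $H_k(\mathcal R(\Theta)\mid Z)\to0$. Let $\rho_k$ be the density of $Z$. By (a) and (b), $\PP(\rho_k(Z)\le L)\to0$ for each $L$. Applying Lemma~\ref{lem:transverse} to $\Phi_*\nu_k$, we get that $\Theta-\Theta'\to0$ in probability. Since the boundary of $\mathcal R$ is null in the limit, $\PP(\mathcal R(\Theta)\neq\mathcal R(\Theta'))\to0$. By conditional independence and Fano's inequality,
\[
H_k(\mathcal R(\Theta)\mid Z)=H_k(\mathcal R(\Theta)\mid Z,\Theta')\le H_k(\mathcal R(\Theta)\mid\mathcal R(\Theta'))\longrightarrow0 .
\]

Given $\eps>0$, choose $s>0$ such that $W=\{|\det DF|\le s\}$ has $m_k(W)\le\eps$ for all $k$. Take a partition $\mathcal P$ of $M$ so fine that $F$ is injective on each atom not contained in $W$. For every partition $\mathcal Q$ of $M$,
\begin{align*}
H_{m_k}(F)&\le H_k(\mathcal P(Y)\mid Z)+\eps\log q\\
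&\le H_k\bigl(\mathcal P(Y)\mid\mathcal Q(Z),\mathcal R(\Theta)\bigr)+H_k(\mathcal R(\Theta)\mid Z)+\eps\log q .
\end{align*}
Let $k\to\infty$, and then let $\mathcal Q$ and $\mathcal R$ run through refining sequences that separate points. We obtain
\[
\limsup_kH_{m_k}(F)\le H_\infty(\mathcal P(Y)\mid Z,\Theta)+\eps\log q\le H_{\mu^1}(F_1)+\eps\log q .
\]
We conclude by (c) and the continuity of the integral of $\log|\det DF|$.
\end{proof}

%======================================================================
\section{\texorpdfstring{$u$}{u}-Gibbs measures}\label{sec:gibbs}
%======================================================================

We now analyze the limit measures according to the sign of the center exponent. We will use the following consequence of $|\partial_sS|\le\theta$. Two orbits $(z_j,s_j)$ and $(\tilde z_j,\tilde s_j)$ of $F_1$, with slopes in $[-C_1,C_1]$, satisfy
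\begin{equation}\label{eq:slopes}
|s_{j+1}-\tilde s_{j+1}|\le\theta|s_j-\tilde s_j|+K\dist(z_j,\tilde z_j).
\end{equation}
So, if $\sum_{j<n}\dist(z_j,\tilde z_j)\le1$, the values of $J_n$ on the two orbits differ by a bounded factor. Applying this to the slopes $\pm C_1$ at a single point, we see that $\|DF^n\|$ and $J_n$ also differ by a bounded factor.

\subsection*{Negative center exponent}

The following lemma is a version of the absolute continuity of Pesin's stable lamination, as used in \cite{BV00}. We prove it because $F$ has critical points.

\begin{lemma}\label{lem:holonomy}
Let $\gamma$ be admissible and let $E\subset\R$ be compact. Suppose that there are $A,b,\chi>0$ such that
\begin{equation}\label{eq:pesin}
\prod_{j<n}\bigl(J^c(\Phi^j(x,\gamma))+b\bigr)\le Ae^{-\chi n}\qquad\text{for all }x\in E,\ n\geq0 .
\end{equation}
If an admissible curve $\tilde\gamma$ is close enough to $\gamma$, there is a continuous map $h\colon E\to\R$, as close to the identity as we wish, such that:
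\begin{enumerate}[label=(\roman*)]
\item the orbits of $(x,\gamma(x))$ and $(h(x),\tilde\gamma(h(x)))$ are asymptotic for all $x\in E$;
\item $|h(E')|\geq|E'|/2$ for all compact $E'\subset E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work with a lift of $F$. Let $\gamma_n,\tilde\gamma_n$ be the images of the two curves. For $x\in E$, let $x_n$ be the abscissa of the $n$-th iterate of $(x,\gamma(x))$, and put
\[
v_n=|\tilde\gamma_n(x_n)-\gamma_n(x_n)|,\qquad w_n=|\tilde\gamma_n'(x_n)-\gamma_n'(x_n)| .
\]
The solution $y$ of $f(y,\tilde\gamma_n(y))=x_{n+1}$ satisfies $|y-x_n|\le Kv_n$. A first-order expansion of $f$ and $g$ gives $v_{n+1}=v_n|\det DF|/J+O(v_n^2)$, where $J$ is evaluated at the slope $\tilde\gamma_n'(x_n)$. Together with \eqref{eq:slopes}, this yields
\[
v_{n+1}\le\bigl(J^c(\Phi^n(x,\gamma))+K(v_n+w_n)\bigr)v_n,\qquad w_{n+1}\le\theta w_n+Kv_n .
\]
Let $\delta=\sup_E(v_0+w_0)$. If $\delta$ is small, induction and \eqref{eq:pesin} show that $K(v_n+w_n)\le b$ for all $n$, and that $v_n+w_n\le K'\delta e^{-\chi'n}$. Here $K',\chi'>0$ depend on $A$ and $\chi$.

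Let $h_n$ be the diffeomorphism of $\R$ for which the $n$-th iterates of $(x,\gamma(x))$ and $(h_n(x),\tilde\gamma(h_n(x)))$ have the same abscissa. For $x\in E$, the sequence $(x_j)$ is a pseudo-orbit, with errors $Kv_j$, of the expanding maps $y\mapsto f(y,\tilde\gamma_j(y))$. Hence, at each time $j\le n$, the $1$-jets of the two curves along these two orbits are within $KK'\delta e^{-\chi'j}$ of each other. Moreover $h_n$ converges uniformly on $E$ to a map $h$, which is close to the identity and satisfies (i).

The derivative $h_n'(x)$ is the ratio of the values of $J_n$ on the two orbits. So $h_n'\geq1/2$ on $E$ if $\delta$ is small, and $|h_n(E')|\geq|E'|/2$. Every neighborhood of the compact set $h(E')$ contains $h_n(E')$ for large $n$. This proves (ii).
\end{proof}

Call a Borel set $A\subset M$ \emph{saturated} if, for any two points with asymptotic orbits, it contains both or neither.

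\begin{proposition}\label{prop:negative}
Let $\nu_k\to\mu$ be standard measures, with projections $m_k$ to $M$. Suppose that $\mu$ is invariant and that $\lambda^c<0$ on a set of positive $\mu$-measure. Let $A_k$ be saturated sets with $m_k(A_k)\to1$. Then there is a point that belongs to infinitely many $A_k$ and lies in the basin of an ergodic measure with negative center exponent.
\end{proposition}

\begin{proof}
Write $\nu_k=\int\ell\,d\Pi_k$. Along a subsequence $\Pi_k\to\Pi$, and then $\mu=\int\ell\,d\Pi$. At almost every point where $\lambda^c<0$, the Birkhoff average of $\log(J^c+b)$ is negative for some rational $b>0$. Such a point satisfies \eqref{eq:pesin} for some rational $A,\chi$. We can therefore find a pair $(\gamma,U,\rho)$ in the support of $\Pi$, and a compact set $E\subset\operatorname{int}U$ with $|E|>0$, such that \eqref{eq:pesin} holds and each point $(x,\gamma(x))$, $x\in E$, lies in the basin of an ergodic measure with negative center exponent.

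Let $\mathcal O$ be a neighborhood of this pair such that, for every $(\tilde\gamma,\tilde U,\tilde\rho)\in\mathcal O$, Lemma~\ref{lem:holonomy} applies and $h(E)\subset\tilde U$. We have $\liminf\Pi_k(\mathcal O)>0$. So there are $\ell_k\in\mathcal O$ whose projections give a mass $\eps_k\to0$ to $M\setminus A_k$.

Let $E_k=\{x\in E:(x,\gamma(x))\notin A_k\}$. Since $A_k$ is saturated, Lemma~\ref{lem:holonomy} gives $|E'|\le K\eps_k$ for every compact $E'\subset E_k$. Thus $|E_k|\to0$, and some $x\in E$ lies outside infinitely many $E_k$.
\end{proof}

\subsection*{Nonnegative center exponent}

Fix $\eps>0$. We say that a backward orbit $z_0,z_1,\dots,z_N$ in $F(M)$, with $F(z_n)=z_{n-1}$, is \emph{good} if
\[
|\det DF(z_n)|\geq e^{-\eps N}\quad\text{and}\quad\|DF^n(z_n)^{-1}\|\le e^{\eps N}\qquad\text{for }1\le n\le N .
\]
Put $\eta=e^{-4\eps N}$.

\begin{lemma}\label{lem:branches}
If $N$ is large, then for each good orbit there are smooth maps $b_n\colon B(z_0,\eta)\to M$, $0\le n\le N$, such that $b_0$ is the identity, $F\circ b_n=b_{n-1}$, $b_n(z_0)=z_n$, and
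\[
\|Db_n\|\le K_0e^{\eps N},\qquad\frac12\le\frac{|\det Db_n(z)|}{|\det Db_n(z_0)|}\le2 .
\]
The constant $K_0$ depends only on $F$.
\end{lemma}

\begin{proof}
We have $\|DF(z_n)^{-1}\|\le Ke^{\eps N}$. By the inverse function theorem, $F$ has an inverse branch through $z_n$ on the ball of radius $K^{-1}e^{-2\eps N}$ around $z_{n-1}$, with Lipschitz constant $Ke^{\eps N}$. Suppose that $b_1,\dots,b_{n-1}$ have been built. The image of $b_{n-1}$ is within $K_0e^{-3\eps N}$ of $z_{n-1}$. So $b_n$ is defined, and its image is within $KK_0e^{-2\eps N}$ of $z_n$. Therefore
\[
\sum_{j=1}^n\frac{\dist(b_j(z),z_j)}{|\det DF(z_j)|}\le NKK_0e^{-\eps N},
\]
which tends to $0$ as $N\to\infty$. This gives the estimate on the determinant. By the remark after \eqref{eq:slopes}, it also shows that $\|DF^n(b_n(z))\|\le K\|DF^n(z_n)\|$, with $K$ independent of $K_0$. Every invertible $2\times2$ matrix satisfies $\|T^{-1}\|=\|T\|/|\det T|$. Hence $\|Db_n\|\le2K\|DF^n(z_n)^{-1}\|$, and the induction closes with $K_0=\max\{1,2K\}$.
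\end{proof}

Let $\mu$ be an invariant probability on $\cX$ that is bounded by a multiple of a standard measure. Almost every point is noncritical. At such a point, a $1$-jet is determined by its base point and its image. So $F_1$ is at most $q$-to-one on a set of full measure. For a $1$-jet $\zeta$, let $\iota(\zeta)$ be minus the logarithm of the conditional probability of $\zeta$ given $F_1(\zeta)$. Then $\int\iota\,d\mu^1=H_{\mu^1}(F_1)\le\log q$.

The next proposition is the key step. It turns tangency into contact of infinite order.

\begin{proposition}\label{prop:rigidity}
Suppose that, $\mu$-almost everywhere, $\lambda^c\geq0$ and the Birkhoff average of $\iota-\log|\det DF|$ is nonnegative. Then the full jet is almost everywhere a function of the $1$-jet.
\end{proposition}

\begin{proof}
We work in the natural extension of $(\cX,\Phi,\mu)$. A sample consists of a pointed curve $(x,\gamma)$ and its past. Let $\zeta_0,\zeta_1,\dots$ be the $1$-jets along the past, and $z_0,z_1,\dots$ their base points. Take two samples that are conditionally independent given $\zeta_0$, and mark the second one with a tilde. We must show that $\gamma$ and $\tilde\gamma$ almost surely have the same jet at $x$.

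Say that two curves have \emph{contact $(r,c)$ at $x$} if their difference $u$ satisfies $u^{(j)}(x)=0$ for $j<r$ and $|u^{(r)}(x)|\geq c$. If the conclusion fails, there are $r\geq2$ and $c>0$ such that the event $E$ that $\gamma$ and $\tilde\gamma$ have contact $(r,c)$ at $x$ has positive probability. Fix $\eps>0$ such that
\begin{equation}\label{eq:eps}
e^{17\eps}\,\theta^{1/(r-1)}<1 .
\end{equation}
From now on $K$ may depend on $r$, $c$ and $\mu$, but not on $N$. Since $|u^{(r+1)}|\le2C_{r+1}$, contact $(r,c)$ at $x$ implies that $u^{(r)}$ keeps its sign and has modulus at least $c/2$ on a neighborhood of $x$ of uniform size. For $x'$ in this neighborhood,
\begin{equation}\label{eq:taylor}
|u'(x')|\geq K^{-1}|x'-x|^{r-1},\qquad|u(x')|\le|x'-x|\,|u'(x')| .
\end{equation}

\smallskip\noindent\emph{Step 1: typical pasts.}
Let $p_N(z\mid\zeta)$ be the conditional probability that $z_N=z$ given $\zeta_0=\zeta$. Each $\zeta_n$ determines $\zeta_{n-1},\dots,\zeta_0$, and $(z_N,\zeta_0)$ almost surely determines $\zeta_N$. Therefore
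\[
-\log p_N(z_N\mid\zeta_0)=\sum_{n=1}^N\iota(\zeta_n).
\]
Backward and forward Birkhoff averages agree. So almost surely, for all large $N$,
\begin{equation}\label{eq:pN}
p_N(z_N\mid\zeta_0)\le e^{\eps N}\,|\det DF^N(z_N)|^{-1}.
\end{equation}
Furthermore $\frac1n\log|\det DF(z_n)|\to0$ by integrability, and $\|DF^n(z_n)^{-1}\|\le K\prod_{j=1}^nJ^c(\zeta_j)^{-1}$. As $\lambda^c\geq0$, the orbit $z_0,\dots,z_N$ is almost surely good for all large $N$. Let $E_N$ be the part of $E$ on which the second sample is good up to time $N$ and satisfies \eqref{eq:pN}. Then $\PP(E_N)\to\PP(E)>0$.

\smallskip\noindent\emph{Step 2: counting inverse branches.}
Cover $M$ by at most $K\eta^{-2}$ closed squares $Q$ of diameter at most $\eta/(10(1+C_1))$. Let $B_Q$ be the ball of radius $\eta/2$ with the same center as $Q$. Let $\cB_Q$ be the set of restrictions to $B_Q$ of the maps $b_N$ that Lemma~\ref{lem:branches} associates with good orbits starting in $Q$. Two elements of $\cB_Q$ whose images meet agree at one point, hence on all of $B_Q$. So distinct elements have disjoint images, and comparing areas gives
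\begin{equation}\label{eq:area}
\sum_{b\in\cB_Q}\sup|\det Db|\le K\eta^{-2}.
\end{equation}

\smallskip\noindent\emph{Step 3: one branch is tangent to a given curve only on a tiny set.}
Fix an admissible curve $\gamma$, a square $Q$ and $b\in\cB_Q$. Let $T(\gamma,Q,b)$ be the closed set of $x\in\R$ such that $(x,\gamma(x))\in Q$ and some admissible curve through $b(x,\gamma(x))$ has an $N$-th image with contact $(r,c)$ with $\gamma$ at $x$. We claim that, for $N$ large and every interval $U$ with $|U|\le2$,
\begin{equation}\label{eq:tiny}
|T(\gamma,Q,b)\cap U|\le K\theta^{N/(r-1)} .
\end{equation}

This set lies in at most four intervals of length $\operatorname{diam}Q$. Let $x,x'$ be two of its points in the same interval. Let $\hat\gamma$ be the image curve that has contact with $\gamma$ at $x$, and let $u=\hat\gamma-\gamma$. The arc of $\hat\gamma$ between $x$ and $x'$ lies in $B_Q$. By uniqueness of lifts, the arc from which it comes is its image under $b$. Thus the $1$-jet of $\hat\gamma$ at $x'$ is the $N$-th image of a $1$-jet based at $b(x',\hat\gamma(x'))$. Since $x'\in T(\gamma,Q,b)$ and $r\geq2$, the $1$-jet of $\gamma$ at $x'$ is the $N$-th image of a $1$-jet based at $b(x',\gamma(x'))$. Both initial slopes lie in $[-C_1,C_1]$.

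By Lemma~\ref{lem:branches}, the two orbits of base points stay within $K_0e^{\eps N}|u(x')|$ of each other. Then \eqref{eq:slopes} and \eqref{eq:taylor} give
\[
|u'(x')|\le2C_1\theta^N+Ke^{\eps N}|u(x')|\le2C_1\theta^N+Ke^{-3\eps N}|u'(x')| .
\]
For large $N$ we get $|u'(x')|\le4C_1\theta^N$. The first inequality in \eqref{eq:taylor} now yields $|x'-x|\le K\theta^{N/(r-1)}$, which proves \eqref{eq:tiny}.

\smallskip\noindent\emph{Step 4: conclusion.}
Given the first sample, the point $\tilde z_N$ has law $p_N(\cdot\mid\zeta_0)$. On $E_N$ it equals $b(z_0)$ for some $Q$ and some $b\in\cB_Q$ with $x\in T(\gamma,Q,b)$, and by \eqref{eq:pN} its probability is at most $e^{\eps N}\sup|\det Db|$. Hence
\[
\PP(E_N)\le e^{\eps N}\sum_Q\sum_{b\in\cB_Q}\sup|\det Db|\cdot\mu\{(x,\gamma):x\in T(\gamma,Q,b)\}.
\]
Since $\mu$ is bounded by a multiple of a standard measure, \eqref{eq:tiny} bounds the last factor by $K\theta^{N/(r-1)}$. With \eqref{eq:area}, we obtain
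\[
\PP(E_N)\le Ke^{\eps N}\eta^{-4}\theta^{N/(r-1)}=Ke^{17\eps N}\theta^{N/(r-1)} .
\]
By \eqref{eq:eps} this tends to $0$, contradicting Step 1.
\end{proof}

\begin{corollary}\label{cor:coalescent}
Let $\mu$ be an invariant standard measure such that $\lambda^c\geq0$ almost everywhere and $H_{\mu^1}(F_1)\geq\int\log|\det DF|\,d\mu$. Then $F$ has a coalescent measure.
\end{corollary}

\begin{proof}
Let $G$ be the set of $1$-jets at which the Birkhoff average of $\iota-\log|\det DF|$ is nonnegative. It has positive measure, and $F_1^{-1}(G)=G$ modulo null sets. So conditioning $\mu$ on $G$ does not change $\iota$, and Proposition~\ref{prop:rigidity} applies to the conditioned measure. Let $\mu'$ be its projection to jets. This is a $u$-Gibbs measure, and the projection to $1$-jets is an isomorphism between $(F_\infty,\mu')$ and its factor. Therefore
\[
H_{\mu'}(F_\infty)=\int\iota\,d\mu'\geq\int\log|\det DF|\,d\mu' .\qedhere
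\]
\end{proof}

%======================================================================
\section{Unstable jets and their preimages}\label{sec:jets}
%======================================================================

\subsection{The separating condition}

\begin{lemma}\label{lem:nocoalescent}
A separating map has no coalescent measure.
\end{lemma}

\begin{proof}
Let $\mu$ be coalescent. Being invariant, it is carried by $\cL$. By the chain rule for entropy, and since $\lambda^c\geq0$,
\[
H_\mu(F^N_\infty)=NH_\mu(F_\infty)\geq N\int\log|\det DF|\,d\mu\geq\int\log J_N\,d\mu .
\]
Let $p(\xi')$ be the conditional probability of $\xi'$ given $F_\infty^N(\xi')$. Jensen's inequality gives
\[
H_\mu(F_\infty^N)-\int\log J_N\,d\mu\le\log\int\frac{d\mu}{p\,J_N}\le\log\int\sum_{\xi'\in\cL,\ F^N_\infty(\xi')=\xi}\frac1{J_N(\xi')}\,d\mu(\xi)<0,
\]
a contradiction.
\end{proof}

\begin{lemma}\label{lem:open}
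The partially hyperbolic, non-flat, separating maps form a $C^\infty$-open set.
\end{lemma}

\begin{proof}
Let $F$ be such a map, separating at time $N$, and let $F^{(k)}\to F$. For large $k$, the maps $F^{(k)}$ are partially hyperbolic with a common set $\cK$. Limits of their unstable jets have infinite backward orbits in $\cK$, so they are unstable jets of $F$. The jets of the level curves converge as well. Hence, if infinitely many $F^{(k)}$ failed to be non-flat, so would $F$.

We claim that there are no distinct unstable jets $\alpha_k\neq\beta_k$ of $F^{(k)}$ that have the same image and, along a subsequence, the same limit. Suppose there are. Parametrize both as formal curves in the plane by the abscissa of their common image. As formal power series,
\[
\Bigl(\int_0^1DF^{(k)}\bigl(\beta_k+s(\alpha_k-\beta_k)\bigr)\,ds\Bigr)(\alpha_k-\beta_k)=0 .
\]
The determinant of this matrix converges, coefficient by coefficient, to the series of $\det DF$ along an unstable jet of $F$. So it is nonzero for large $k$. Formal power series have no zero divisors, hence $\alpha_k=\beta_k$. This proves the claim.

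Suppose now that, for infinitely many $k$, the separating sum at time $N$ is at least $1$ at some unstable jet $\xi_k$ of $F^{(k)}$. By the claim, applied at the last time two orbits differ, distinct $N$-th preimages of $\xi_k$ cannot have a common limit. By compactness their number is bounded. Along a subsequence they converge to distinct $N$-th preimages of an unstable jet of $F$, and the sum at this jet is at least $1$. This is a contradiction.
\end{proof}

\subsection{Analytic skew-products}

Here $I$ is an interval, $F(x,t)=(dx,g(x,t))$ is partially hyperbolic, and $g$ is real-analytic. The letter $w$ denotes a complex variable.

\begin{lemma}\label{lem:analytic}
There are $y_0>0$ and a uniformly bounded family $\cU$ of holomorphic functions on $\{|\Imag w|<y_0\}$ with the following properties. Every unstable jet over $x\bmod1$ is the jet at $x$ of some $\gamma\in\cU$. Each of its preimages in $\cL$ is the jet at $(x+j)/d$, for some $j\in\{0,\dots,d-1\}$, of a function $\delta\in\cU$ such that
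\begin{equation}\label{eq:functional}
\gamma(w)=g\Bigl(\frac{w+j}d,\ \delta\Bigl(\frac{w+j}d\Bigr)\Bigr).
\end{equation}
Every $\gamma\in\cU$ satisfies at least one such equation.
\end{lemma}

\begin{proof}
Take a complex neighborhood of $M$ on which $|\partial_tg|\le\theta'd$, with $\theta'<1$, and $|\partial_xg|\le L$. Put $C=L/(1-\theta')$. Let $\mathcal H$ be the set of holomorphic functions $\delta$ on $\{|\Imag w|<y_0\}$ with $\delta(\R)\subset I$ and $|\delta'|\le C$. If $y_0$ is small, their graphs lie in the chosen neighborhood. For $\delta\in\mathcal H$ and $j\in\Z$, the right side of \eqref{eq:functional} then has derivative at most $L/d+\theta'C\le C$, so it belongs to $\mathcal H$.

An unstable jet is a limit of jets of iterates of horizontal lines. By Montel's theorem it is the jet of an element of $\mathcal H$. Let $\cU$ consist of the elements of $\mathcal H$ that have an unstable jet at some real point. Equation \eqref{eq:functional} holds for the Taylor series, hence on the strip. The last assertion follows from $F_\infty(\cL)=\cL$.
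\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(i)]
Each use of \eqref{eq:functional} multiplies the width of the strip by $d$, so the functions in $\cU$ are entire. Let $G(y)$ be the supremum of $\log^+|\gamma(w)|$ over $\gamma\in\cU$ and $|\Imag w|\le y$. By \eqref{eq:functional},
\[
G(dy)\le\max\{2\pi my,\ kG(y)\}+K .
\]
Put $Y_n=d^ny_0/2$ and $b_n=G(Y_n)/Y_n$. Then $b_{n+1}\le\max\{2\pi m/d,\ (k/d)\,b_n\}+o(1)$. Since $k<d$, we get $\limsup b_n\le2\pi m/d$.

Write $\phi(x)=\sum_{|l|\le m}c_le^{2\pi\ii lx}$, where $c_{-m}\neq0$, and evaluate \eqref{eq:functional} at $w=\ii dY_n$. The term $P(\delta(\cdot))$ is at most $\exp\bigl((2\pi mk/d+o(1))Y_n\bigr)$, which is $o(e^{2\pi mY_n})$. Hence
\[
\lim_{n\to\infty}e^{-2\pi mY_n}\gamma(\ii dY_n)=c_{-m}\,e^{-2\pi\ii mj/d}.
\]
So $\gamma$ determines $mj$ modulo $d$, which leaves at most $\gcd(m,d)$ values of $j$. For each of them, \eqref{eq:functional} is a polynomial equation of degree $k$ for $\delta$ over the field of meromorphic functions, so it has at most $k$ solutions. An unstable jet therefore has at most $k\gcd(m,d)<d$ preimages in $\cL$, and $F$ is separating.

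The same limit shows that no $\gamma\in\cU$ is constant. So $P'\circ\gamma$ is a nonzero analytic function. Since $\det DF=dP'(t)$ and the level curves of $f$ are vertical, $F$ is non-flat.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:D}(ii)]
Consider the maps $g=Q+\phi$, where
\[
Q(x,t)=ct^k+\sum_{l<k}a_l(x)t^l,\qquad\phi(x)=\frac{\kappa}{\cosh2\pi y-\cos2\pi x}.
\]
Here $k\geq2$, the constants $c$ and $\kappa$ are nonzero, $y>0$, and the $a_l$ are trigonometric polynomials. Polynomials in $t$ with trigonometric polynomial coefficients are $C^\infty$-dense. They also approximate any real-analytic function uniformly on some complex neighborhood of $M$. Taking $k$ and $y$ large, and then $c$ and $\kappa$ small, we see that the maps $Q+\phi$ have the same two properties. It remains to prove that all those that are partially hyperbolic are non-flat and separating.

The poles of $\phi$ are simple and lie at $\pm\ii y+\Z$. Iterating \eqref{eq:functional} shows that the functions of $\cU$ are meromorphic on $\mathbb C$. If they are all holomorphic for $|\Imag w|<y'$, then they are holomorphic for $|\Imag w|<d\min\{y',y\}$. Hence they are holomorphic for $|\Imag w|<dy$.

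In \eqref{eq:functional}, the term coming from $Q$ is therefore holomorphic near the line $\Imag w=dy$. So the poles of $\gamma$ on this line are exactly the points of $\ii dy-j+d\Z$. They are simple, and their residue $\varrho\neq0$ is the same for all $\gamma\in\cU$. In particular $\gamma$ determines $j$.

Suppose that $\delta_1,\delta_2\in\cU$ solve \eqref{eq:functional} with this $j$. Then $Q(w,\delta_1(w))=Q(w,\delta_2(w))$, so $\delta_1$ and $\delta_2$ have the same poles on the line $\Imag w=dy$. Write
\[
Q(w,t_1)-Q(w,t_2)=(t_1-t_2)\,\hat Q(w,t_1,t_2).
\]
At a common pole, $\hat Q(w,\delta_1,\delta_2)$ has a pole of order $k-1$ with leading coefficient $ck\varrho^{k-1}$. So it is not identically zero, and $\delta_1=\delta_2$. Thus each unstable jet has only one preimage in $\cL$, and $F$ is separating.

The same computation shows that $\partial_tQ(w,\delta)=\hat Q(w,\delta,\delta)$ is nonzero for every $\delta\in\cU$. On each vertical fiber, $\partial_tQ$ is a nonzero polynomial. So $F$ is non-flat.
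\end{proof}

%======================================================================
\section{An upper bound for the emergence of \texorpdfstring{$F$}{F}}\label{sec:emergence}
%======================================================================

We will use Krengel's stochastic ergodic theorem \cite[Section~3.4]{Kr85}.

\begin{theorem}[Krengel]\label{thm:krengel}
Let $\mathsf P$ be a positive linear contraction of $L^1$ of a probability space. For each $\rho\in L^1$, the averages $\frac1n\sum_{j<n}\mathsf P^j\rho$ converge in measure to a $\mathsf P$-invariant integrable function.
\end{theorem}

Let $\acc(z)$ be the set of accumulation points of $(\emp_n(z))_{n\geq1}$. The map $\acc$ is a Borel map from $M$ to the space of compact sets of probabilities. Call $A\subset M$ \emph{statistical} if it is the preimage of a Borel set under this map. A statistical set is saturated and satisfies $F^{-1}(A)=A$.

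\begin{proposition}\label{prop:main}
Let $F$ be partially hyperbolic and non-flat, with no coalescent measure. Let $A_k$ be statistical sets of positive area. Assume that either $\Leb(A_k)\to0$, or no $A_k$ carries an absolutely continuous invariant probability. Then there is a point that belongs to infinitely many $A_k$ and lies in the basin of an ergodic measure with negative center exponent.
\end{proposition}

\begin{proof}
By the density theorem, there is a rectangle $R_k$ in which $A_k$ has relative area at least $1-1/k$. Let $\nu_k=\nu_{R_k,n_k}$, where $n_k\geq k(1+K_{R_k})$, and let $m_k$ be its projection to $M$. Then $m_k(A_k)\geq1-1/k$. Assumption (a) of Proposition~\ref{prop:singular} is clear, and (c) follows from Lemma~\ref{lem:production}.

We now check (b). If $\Leb(A_k)\to0$, take $B_k=A_k$. In the other case, consider the part of $m_k$ that comes from $R_k\cap A_k$. It has mass at least $1-1/k$. Its density $\bar\rho$ is a Ces\`aro average, for the operator $\mathsf P$ of Lemma~\ref{lem:production}, of densities carried by $A_k$. By Theorem~\ref{thm:krengel}, as $n_k\to\infty$ with $k$ fixed, $\bar\rho$ converges in measure to an invariant density carried by $A_k$. This density is zero by hypothesis. So we may choose $n_k$ so large that $B_k=\{\bar\rho>1/k\}$ has area at most $1/k$. Then $m_k(B_k)\geq1-2/k$.

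Pass to a subsequence such that $\nu_k\to\mu$. By Proposition~\ref{prop:singular}, $\mu$ is an invariant standard measure with $H_{\mu^1}(F_1)\geq\int\log|\det DF|\,d\mu$. As there is no coalescent measure, Corollary~\ref{cor:coalescent} shows that $\lambda^c<0$ on a set of positive $\mu$-measure. Proposition~\ref{prop:negative} gives the required point.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Assume that $F$ has no coalescent measure. Suppose that the law of $\acc$ under $\Leb$ is not carried by a finite set. Then there are infinitely many pairwise disjoint statistical sets of positive area, and their areas tend to zero. By Proposition~\ref{prop:main}, infinitely many of them share a point, which is absurd. So, up to a null set, $M$ is a finite union of sets of positive area of the form
\[
A=\{z:\acc(z)=\mathcal C\}.
\]

Fix one of them. Suppose first that $A$ carries an absolutely continuous invariant probability $m$. For $m$-almost every $z$, the set $\acc(z)$ consists of the ergodic component of $z$. As $\acc$ is constant on $A$, the measure $m$ is ergodic and $\mathcal C=\{m\}$.

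Otherwise, apply Proposition~\ref{prop:main} to the constant sequence $A_k=A$. It gives a point of $A$ in the basin of an ergodic measure $m$ with negative center exponent. Again $\mathcal C=\{m\}$.

In both cases $A$ is the basin of $m$. This proves the first alternative.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Openness is Lemma~\ref{lem:open}, and Lemma~\ref{lem:nocoalescent} excludes coalescent measures. Theorem~\ref{thm:B} then gives the Palis property, and hence bounded emergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $R=\max_I|t|$ and $s=\min_I|t|$. The values of $a+\alpha\sin2\pi x-t^2$ on $M$ fill a subinterval of $I$ of length $R^2-s^2+2|\alpha|$. If $s=0$, then $|I|\le2R$, so $R<2$. If $s>0$, then $|I|=R-s$, so $R+s<1$. In both cases $|\partial_tg|\le2R<4\le d$, and $F$ is partially hyperbolic. Theorem~\ref{thm:D}(i) applies with $k=2$ and $m=1$, so $F$ is non-flat and separating. The conclusion follows from Theorem~\ref{thm:C}.
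\end{proof}

\end{document}
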